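\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\pP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\inp}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Graph Matrices on Spread Vectors and\\ the Length of Semidefinite Proofs for Clique}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we prove optimal lower bounds on the length of semidefinite cutting plane proofs that a random graph has no $k$-clique, for $k$ within a constant factor of its clique number. The proofs may combine the semidefinite Lov\'asz--Schrijver rule with arbitrary sound two-premise cuts. They may have any depth, use any real coefficients, and reuse every inequality they derive. We show that they need $n^{\Omega(\log n)}$ inequalities to certify any constant-factor approximation to the clique number of $G(n,1/2)$. At the appropriate edge density, they need $n^{\Omega(k)}$ inequalities for every $k$ from a constant up to a fixed power of $n$.

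Graph matrices have mainly been used to bound the degree of semidefinite proofs. To bound length, we prove an estimate for graph matrices on spread vectors, which may depend arbitrarily on the graph. We combine it with a recoupling argument which allows an adversary to give up most of the vertices it has committed to.
\end{abstract}

\section{Introduction}

\subsection{Background on certifying the absence of cliques}
The graph matrices of Ahn, Medarametla, and Potechin \cite{AMP} grew out of the following question: can semidefinite programming efficiently certify that a random graph has no large clique? The known lower bounds for this certification problem are of three kinds.
\begin{enumerate}
\item \emph{Rank and degree.} Feige and Krauthgamer \cite{FK} proved that the semidefinite Lov\'asz--Schrijver hierarchy $LS_+$ \cite{LS} needs $\Omega(\log n)$ rounds on $G(n,1/2)$. Barak et al.\ \cite{BHK} used graph matrices to prove a corresponding degree bound for Sum-of-Squares.
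\item \emph{Length in resolution.} For random graphs, $n^{\Omega(k)}$ bounds are known for tree-like resolution \cite{BGL} and regular resolution \cite{ABR}. For general resolution, there are weaker exponential bounds when $k$ is polynomially large \cite{BIS,Pang}, and Atserias \cite{Ats} recently proved an $n^{\Omega(k)}$ bound for specially constructed graphs.
\item \emph{Length in stronger systems, with restrictions.} De Rezende, Potechin, and Risse \cite{RPR} proved a tight bound for Sherali--Adams with bounded coefficients. There are also bounds for tree-like systems with short lines \cite{REGR}, and for cutting planes when vertices are encoded in binary \cite{REGJR}. The latter paper proposes tree-like cutting planes as the next case for the usual unary encoding.
\end{enumerate}
A rank bound shows that it is expensive to generate \emph{all} inequalities of the required rank. A cutting plane algorithm does something else. It generates a few well-chosen inequalities, adds them to its relaxation, and repeats, so it can reach a very high rank quickly. Ruling out such algorithms requires a lower bound on the length of dag-like proofs. The length bounds for $LS_+$ which we know from the literature, such as \cite{PS}, are for tree-like or static proofs. Dash's dag-like bound \cite{Dash} is for a weaker linear rule on structured formulas.

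\subsection{Our results}
We prove that dag-like $LS_+$, even when combined with semantic cutting planes, needs length $n^{\Omega(k)}$ to refute a $k$-clique in a random graph whose clique number is of order $k$ (Theorem~\ref{thm:main}). The bound has the following properties:
\begin{enumerate}
\item It matches exhaustive search up to the constant in the exponent.
\item It applies to the standard integer program for clique, with no restriction on depth, coefficients, or reuse.
\item It covers fixed $k$, the graph $G(n,1/2)$, and $k$ as large as $n^{\Omega(1)}$.
\item It holds for every graph whose common neighborhoods have roughly the expected sizes.
\end{enumerate}
In particular, it extends the bound of \cite{ABR} from regular resolution to general resolution, cutting planes, and $LS_+$, for $k$ up to a small power of $n$.

\subsection{Sources of the techniques}
We go through the proof line by line and discard a small set of inputs at each line. This plan comes from Razborov's approximation method \cite{Raz}, in the form used for dag-like lifting \cite{GGKS,LMMPZ}. We use spread distributions and robust sunflowers \cite{Ros,ALWZ}, density-restoring partitions \cite{GPW}, and a version of matrix scaling \cite{Sin}. Organizing a Fourier expansion by vertex separators follows \cite{AMP,RPR}. The main new steps are the recoupling argument of Section~\ref{sec:shrink} and the treatment of the semidefinite rule in Section~\ref{sec:rules}.

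\subsection{Notation}
Throughout, $G$ is a graph on $[n]$. We write $A\sim B$ if every vertex of $A$ is adjacent to every vertex of $B$, and $N(B)$ for the set of common neighbors of $B$. All measures are finitely supported, and are nonnegative unless we say otherwise. Inequalities between measures are pointwise.

\section{Semidefinite cutting plane proofs and their length}

\subsection{Definition of the proof system}
Partition $[n]$ into \emph{blocks} $V_1,\dots,V_k$ whose sizes differ by at most one. A \emph{transversal} is a set with exactly one vertex in each block, which we identify with its indicator vector $z$. A \emph{line} is an affine function $\ell(z)$, read as the inequality $\ell\ge0$.

\begin{definition}[Refutations]\label{def:ref}
A \emph{refutation} is a sequence of lines ending with the constant $-1$. Its \emph{length} is the number of lines. A \emph{premise} is any nonnegative combination of earlier lines and the constant $1$. Each line $\ell$ must be of one of the following kinds:
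\begin{enumerate}
\item (Axiom) Either $\ell\ge 0$ on all transversals, or $\ell=1-z_u-z_v$ for distinct non-adjacent $u,v$.
\item (Cut) There are premises $\ell',\ell''$ such that every transversal with $\ell'\ge0$ and $\ell''\ge0$ has $\ell\ge0$.
\item (Semidefinite step) There are premises $\ell_v$, $v\in[n]$, and affine functions $g_s$ such that
\begin{equation}\label{eq:ls}
\ell=\sum_v z_v\ell_v+\sum_s g_s^2\qquad\text{on all transversals.}
\end{equation}
\end{enumerate}
\end{definition}

\begin{example}[Independent sets]
For an independent set $I$, one semidefinite step gives
\[
1-\sum_{v\in I}z_v=\sum_{u\ne v\in I}z_u(1-z_u-z_v)+\Big(1-\sum_{v\in I}z_v\Big)^2 .
\]
\end{example}

Definition~\ref{def:ref} contains the usual systems.
\begin{enumerate}
\item In $LS_+$ \cite{LS,GHP}, a new linear inequality is a nonnegative combination of earlier ones, their products with $z_v$ and $1-z_v$, squares of affine functions, and $\pm(z_v^2-z_v)$. This has the form \eqref{eq:ls}, because $1$ and $1-z_v$ are sums of variables on transversals.
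\item Chv\'atal--Gomory cuts and resolution steps are cuts in our sense.
\item The inequalities $0\le z_v\le 1$ and $\sum_vz_v\ge k$ are axioms. Thus a derivation of $\sum_vz_v\le k-1$ from the standard integer program for clique gives a refutation.
\end{enumerate}

\subsection{Length bounds on refutations}
\begin{definition}[Typical graphs]
We say that $G$ is \emph{$p$-typical} if for every block $V_i$ and every $B\subseteq[n]$ with $|B|\le k$,
\[
\big|\,|N(B)\cap V_i|-p^{|B|}|V_i|\,\big|\le n^{0.51}.
\]
\end{definition}
For $k\le n^{0.01}$, Hoeffding's inequality and a union bound show that $G(n,p)$ fails to be $p$-typical with probability at most $2k(n+1)^k\exp(-n^{0.02}/2)=o(1)$.

\begin{theorem}[Main theorem]\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for all sufficiently large $n$. Let $\xi\ge1$, $2\le k\le n^{c/\xi}$, and $n^{-\xi/k}\le p\le1$. If $G$ is $p$-typical, then every refutation has length at least
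\[
n^{ck/\xi^2}.
\]
In particular, this holds with high probability for $G(n,p)$.
\end{theorem}

\begin{example}[The uniformly random graph]
The clique number of $G(n,1/2)$ is $(2+o(1))\log_2n$. For any constant $C>2$, take $k=\lfloor C\log_2n\rfloor$ and $\xi=C$. Refutations then need length $n^{\Omega((\log n)/C)}$. Enumerating all cliques gives a resolution refutation of length $n^{O(\log n)}$.
\end{example}

\begin{example}[Fixed and polynomial $k$]
Let $4\le k\le n^{c/3}$ and $p=n^{-3/k}$. With high probability $G(n,p)$ has no $k$-clique, and its shortest refutation has length $n^{\Theta(k)}$.
\end{example}

\subsection{Parameters}\label{sec:par}
For the rest of the paper, we assume the hypotheses of Theorem~\ref{thm:main}. We fix a small absolute constant $c_1$, take $c$ much smaller than $c_1$, and set
\begin{gather*}
\delta=10^{-5},\qquad \eps=k^{-10},\qquad q=\lceil10^5\xi\rceil,\qquad m=\lceil k/q\rceil,\\
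w=c_1k/\xi^2,\qquad d=10^5w,\qquad t=10^3d,\qquad W=2qt.
\end{gather*}
Every refutation has length at least $\lfloor n/k\rfloor/2$. Otherwise some transversal avoids all vertices in the non-edge axioms used, and hence satisfies every line. This proves the theorem when $w<20$, so we assume that $w\ge20$. Then $k\ge\xi^2/c_1$, and our choices give
\begin{equation}\label{eq:par}
q\le \frac{k}{1000},\qquad W\le m\le \frac k4,\qquad p^{-m}\le n^{2\delta},\qquad p^{-W}k^{100q}\le n^{\delta},\qquad 2^W\le n^{w/4}.
\end{equation}

\paragraph{Agenda for the proof of Theorem~\ref{thm:main}:}
We split the blocks into $q$ groups, each small enough to contain many cliques. We test lines against \emph{flowers}. A flower consists of a small clique, its core, together with a well-spread distribution of cliques in each group.
\begin{enumerate}
\item In Section~\ref{sec:norm}, we use graph matrices to count adjacent pairs drawn from spread distributions.
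\item In Section~\ref{sec:flowers}, we define flowers and show how to make them more spread by enlarging the core.
\item In Section~\ref{sec:rules}, we turn a very spread flower which violates a line into a flower which violates one of its premises.
\item In Section~\ref{sec:shrink}, we recombine many flowers with large cores into one with a small core. This is what removes any dependence on the depth of the proof.
\item In Section~\ref{sec:proof}, we put these steps together.
\end{enumerate}

\section{Norm bounds on graph matrices for spread vectors}\label{sec:norm}

\begin{definition}[Spread measures]
For a measure $\nu$ on subsets of $[n]$, let $\nu[A]=\nu\{Z:A\subseteq Z\}$, and let $|\nu|=\nu[\emptyset]$. We say that $\nu$ is \emph{$Q$-spread} if $\nu[A]\le Q^{-|A|}$ for all $A$, including $A=\emptyset$. It is \emph{$Q$-spread over $\sigma$} if all sets in its support contain $\sigma$ and its image under $Z\mapsto Z\setminus\sigma$ is $Q$-spread.
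\end{definition}
Restricting a measure, or replacing each set by a subset, preserves spreadness. If $\nu$ is $Q$-spread and $C\ge1$, then any probability measure $\nu'\le C\nu$ is $(Q/C)$-spread.

\subsection{The norm bound}
Let $y(u,v)=p^{-1}\mathbf 1[u\sim v]$ and $\chi(u,v)=y(u,v)-1$. Both are at most $1/p$ in absolute value.

\begin{definition}[Shapes and graph matrices]
A \emph{shape} $\alpha$ is a bipartite graph with left side $[a]$ and right side $[b]$, where $a,b\le2m$, in which each edge is labeled \emph{centered} or \emph{plain}. For sets $X,Z\subseteq[n]$ of sizes $a,b$, listed in increasing order, define
\[
M_\alpha(X,Z)=\prod_{ij\text{ centered}}\chi(X_i,Z_j)\prod_{ij\text{ plain}}y(X_i,Z_j).
\]
A \emph{separator} is a set of vertices of $\alpha$ which meets every edge.
\end{definition}

\begin{theorem}\label{thm:norm}
Let $\alpha$ have $e$ edges, $f$ of them centered, and let $C$ be a separator. Suppose that there is a matching of $s$ centered edges whose endpoints on one side all lie in $C$ and whose endpoints on the other side all lie outside $C$. Then for all $n^{0.97}$-spread measures $\lambda$ and $\nu$ on sets of sizes $a$ and $b$,
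\[
|\lambda^\top M_\alpha\nu|\le2^fp^{-e}n^{0.03|C|-0.24s}.
\]
\end{theorem}
\begin{proof}
Let $Q=n^{0.97}$, and let $A$ and $B$ be the left and right parts of $C$. By symmetry, we may assume that the matching has its left endpoints in $A$. Write $M_\alpha(X,Z)=M_1(X,Z_B)M_2(X_A,Z)$, where $M_1$ comes from the $e_1$ edges meeting $B$ and $M_2$ from the other $e_2$ edges. For $\zeta\in[n]^B$, let $\nu_\zeta$ be the restriction of $\nu$ to $Z_B=\zeta$. For $x\in[n]^A$, let $\Phi_\zeta(x)=\sum_Z\nu_\zeta(Z)M_2(x,Z)$. Since $\lambda\{X_A=x\}\le Q^{-|A|}$, Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
|\lambda^\top M_\alpha\nu|\le p^{-e_1}(n/Q)^{|A|}\sum_\zeta\big(\E_x\Phi_\zeta(x)^2\big)^{1/2},
\end{equation}
where $x$ is uniform in $[n]^A$. The coordinates of $x$ are independent, so
\[
\E_x\Phi_\zeta(x)^2=\sum_{Z,Z'}\nu_\zeta(Z)\nu_\zeta(Z')\prod_{i\in A}\Gamma_i(Z,Z').
\]
Here $\Gamma_i$ is the average over $x_i$ of the factors of $M_2(x,Z)M_2(x,Z')$ which involve $x_i$. If $i$ has $d_i$ edges in $M_2$, of which $f_i$ are centered, then $|\Gamma_i|\le p^{-2d_i}$.

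Suppose that $i$ is matched to $j$ and $Z_j\notin Z'$. Then $Z_j$ occurs in just one factor of $\Gamma_i$, namely $\chi(x_i,Z_j)$. Expand the other centered factors as $y-1$. This gives $2^{2f_i-1}$ terms of the form $\pm p^{-l}\chi(x_i,Z_j)\mathbf 1[x_i\in N(D)]$, where $|D|\le l\le2d_i-1<k$ and $Z_j\notin D$. By typicality,
\[
\frac1n\Big|p^{-1}|N(D\cup\{Z_j\})|-|N(D)|\Big|\le2p^{-1}kn^{-0.49}.
\]
Hence $|\Gamma_i|\le4^{f_i}p^{-2d_i}kn^{-0.49}$ in this case.

For a set $J$ of matched right vertices, the pairs $(Z,Z')$ with $Z_J\subseteq Z'$ have mass at most $Q^{-2|B|-|J|}$. Indeed, once $Z$ is fixed, $Z'$ must contain $|B|+|J|$ given vertices. Summing over $J$,
\[
\E_x\Phi_\zeta(x)^2\le4^fp^{-2e_2}Q^{-2|B|}\big(kn^{-0.49}+Q^{-1}\big)^s\le4^fp^{-2e_2}Q^{-2|B|}n^{-0.48s}.
\]
Substituting this into \eqref{eq:cs} proves the theorem.
\end{proof}

\subsection{Counting adjacent pairs}
Define $\phi(X,Z)=p^{-|X||Z|}\mathbf 1[X\sim Z]=\prod_{i,j}y(X_i,Z_j)$.

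\begin{lemma}[Counting lemma]\label{lem:count}
If $\lambda,\nu$ are $n^{0.97}$-spread measures on sets of size at most $2m$, then
\[
\Big|\sum_{X,Z}\lambda(X)\nu(Z)\phi(X,Z)-|\lambda||\nu|\Big|\le n^{-0.04}.
\]
\end{lemma}
\begin{proof}
There are at most $k^2$ pairs of sizes, so it suffices to prove the bound $2n^{-0.05}$ for fixed sizes $a,b$. For an ordered edge set $E$ and a matching $M\subseteq E$, let $F_E(M)$ be the set of edges of $E$ which share an endpoint with an earlier edge of $M$. The greedy matching of $H\subseteq E$ equals $M$ exactly when $M\subseteq H\subseteq M\cup F_E(M)$. Grouping the terms of $\prod_e(1+\chi_e)$ accordingly gives
\begin{equation}\label{eq:greedy}
\prod_{e\in E}y_e=\sum_M\ \prod_{e\in M}\chi_e\prod_{e\in F_E(M)}y_e .
\end{equation}
Apply this with $E=[a]\times[b]$. The empty matching contributes $|\lambda||\nu|$.

For a matching $M$ of size $s\ge1$, let $E'$ consist of the edges of $F_E(M)$ whose left endpoint is outside $V(M)$. Their right endpoints lie in $V(M)$. Apply \eqref{eq:greedy} again to $E'$, and call the new matching $M'$. There are at most $(4m^2)^s(2m+1)^s\le k^{3s}$ pairs $(M,M')$. Each gives a shape with at most $4ms$ edges, at most $2s$ of which are centered. There are two cases.
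\begin{enumerate}
\item If $|M'|\ge s/2$, use the separator $V(M)$ and the matching $M'$.
\item If $|M'|<s/2$, use the separator consisting of $V(M')$ and the left endpoints of $M$. As the matching, use the edges of $M$ whose right endpoint is outside $V(M')$.
\end{enumerate}
In both cases Theorem~\ref{thm:norm} applies with a separator of size at most $2s$ and a matching of size at least $s/2$. By \eqref{eq:par}, the total error is at most $\sum_{s\ge1}(4k^3p^{-4m}n^{-0.06})^s\le2n^{-0.05}$.
\end{proof}

We also need a spread measure to remain spread inside a typical common neighborhood.

\begin{lemma}[Extension lemma]\label{lem:ext}
Let $\nu$ be a $Q$-spread probability measure on sets of size at most $m$, where $Q\ge2n^{0.97}$. Let $\lambda$ be an $n^{0.97}$-spread measure on sets of size at most $h\le m$. For every $T$ outside a family of $\lambda$-measure at most $\eps$, there is a $(Qp^hk^{-30})$-spread probability measure $\nu^T$ with
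\[
\nu^T(Z)\le(1+\eps)\,\phi(T,Z)\,\nu(Z).
\]
\end{lemma}
\begin{proof}
Let $\kappa_T(Z)=\phi(T,Z)\nu(Z)$. Applying Lemma~\ref{lem:count} to a restriction of $\lambda$ shows that the sets $T$ with $|\kappa_T|<1-\eps/4$ have measure at most $4n^{-0.04}/\eps\le\eps/2$.

For $l\ge1$, restrict $\nu\otimes\nu$ to the pairs with $|Z\cap Z'|=l$, and let $\nu^{(l)}$ be its image under $(Z,Z')\mapsto Z\cup Z'$. If $A\subseteq Z\cup Z'$, then $Z'$ contains $A\setminus Z$ and one of at most $m^l$ subsets of $Z$ of size $l$. Summing over the possible values of $A\cap Z$ gives $\nu^{(l)}[A]\le(2/Q)^{|A|}(m/Q)^l$. Thus $(Q/m)^l\nu^{(l)}$ is $(Q/2)$-spread. For these pairs $\phi(T,Z)\phi(T,Z')=p^{-l|T|}\phi(T,Z\cup Z')$, so Lemma~\ref{lem:count} gives
\begin{equation}\label{eq:energy}
\sum_T\lambda(T)\sum_{|Z\cap Z'|=l}\kappa_T(Z)\kappa_T(Z')\le2\Big(\frac{m}{Qp^h}\Big)^l .
\end{equation}

Let $Q'=Qp^hk^{-29}$. Call $Z$ \emph{heavy} for $T$ if it has a nonempty subset $A$ with $\kappa_T[A]>Q'^{-|A|}$. A heavy $Z$ satisfies $\sum_{Z':Z\cap Z'\ne\emptyset}\kappa_T(Z')Q'^{|Z\cap Z'|}>1$. By \eqref{eq:energy},
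\[
\sum_T\lambda(T)\,\kappa_T\{\text{heavy sets}\}\le2\sum_{l\ge1}(mk^{-29})^l\le k^{-27}.
\]
Hence the heavy sets have $\kappa_T$-mass at most $\eps/4$, except for a family of $T$ of measure at most $\eps/2$. For $T$ outside both exceptional families, delete the heavy sets from $\kappa_T$ and normalize. The normalizing factor is at most $1+\eps$, so the result is $(Q'/2)$-spread.
\end{proof}
When $\nu$ is spread over $\sigma$, we apply this lemma to the sets $Z\setminus\sigma$, put $\sigma$ back, and still write $\nu^T$.

\section{Flowers}\label{sec:flowers}

\subsection{Definition of flowers}
Split the blocks into $q$ groups, where group $j$ has $m_j$ blocks and $1\le m_j\le m$. For a vertex set $A$, let $A_j$ be its part in group $j$, and let $A_{-j}=A\setminus A_j$. Let $\Omega_j$ be the set of cliques consisting of one vertex from each block of group $j$. We view $\Omega_1\times\dots\times\Omega_q$ as a set of transversals. On this set, we write each affine function as $\ell=\sum_j\ell^j(x_j)$ with $x_j\in\Omega_j$.

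Let $\mu_j$ be the distribution on $\Omega_j$ which goes through the blocks in order, each time choosing a uniformly random common neighbor of the earlier choices. For any set $B$ of at most $m$ vertices outside group $j$ and any $A$,
\begin{equation}\label{eq:mu}
\mu_j\{x:A\subseteq x,\ x\sim B\}\le2p^{m_j|B|}n^{-0.999|A|}.
\end{equation}
Indeed, by typicality and \eqref{eq:par}, each choice lies in $N(B)$ with conditional probability at most $(1+n^{-0.4})p^{|B|}$. It equals a prescribed vertex with conditional probability at most $4kp^{-m}/n\le p^{|B|}n^{-0.999}$.

From now on, let
\[
R=n^{0.98},\qquad r=Rn^{-3\delta}.
\]

\begin{definition}[Flowers]
A \emph{flower} $F=(\rho,\nu_1,\dots,\nu_q)$ consists of a clique $\rho$, called the \emph{core}, and probability measures $\nu_j$ on $\Omega_j$ such that every $x\in\supp\nu_j$ satisfies $\rho_j\subseteq x$ and $x\sim\rho_{-j}$. It is \emph{$Q$-spread} if each $\nu_j$ is $Q$-spread over $\rho_j$. It \emph{violates} $\ell$ if $\ell<0$ on all of $\prod_j\supp\nu_j$. We say that $F$ is
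\begin{enumerate}
\item \emph{ordinary} if it is $R$-spread and $|\rho|\le W$;
\item \emph{rich} if it is $n^{0.995}$-spread and $|\rho|\le W-1$;
\item \emph{small} if it is $Rn^{-\delta}$-spread and, for all $j$, $|\rho_j|\le d$ and $\nu_j\le n^dp^{-m_j|\rho_{-j}|}\mu_j$.
\end{enumerate}
\end{definition}

\subsection{Admissible flowers}
As we go through a refutation, we discard some cliques and some cores. We record what remains by sets $\cU_j\subseteq\Omega_j$ and a family $\cY$ of subsets of $[n]$ which is closed under taking subsets. Let $Y$ be the random set which contains each vertex independently with probability $1/r$.

\begin{definition}
A flower is \emph{admissible} if $\rho\in\cY$ and $\supp\nu_j\subseteq\cU_j$ for all $j$. The family $\cY$ is \emph{stable} if $\pP[Y\cup\sigma\in\cY]\ge n^{-2W}$ for every $\sigma\in\cY$ with $|\sigma|\le W$.
\end{definition}

The next lemma is the standard second moment argument for robust sunflowers.

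\begin{lemma}\label{lem:stable}
Let $\cY$ be stable, and let $\sigma\in\cY$ with $|\sigma|\le W$. If $\lambda$ is an $Rn^{-2\delta}$-spread measure on sets of size at most $m$, then $\lambda\{T:\sigma\cup T\notin\cY\}\le\eps$.
\end{lemma}
\begin{proof}
Otherwise, conditioning on these sets gives an $(\eps rn^\delta)$-spread probability measure $\lambda'$. Let $L=\lceil3W\log_2n\rceil$, and let $Y'$ be a random set of density $1/(rL)$. The random variable $\sum_T\lambda'(T)(rL)^{|T|}\mathbf 1[T\subseteq Y']$ has mean $1$ and second moment
\[
\E_{T,T'\sim\lambda'}(rL)^{|T\cap T'|}\le\E_T\sum_{A\subseteq T}(rL)^{|A|}\lambda'[A]\le\Big(1+\frac{L}{\eps n^\delta}\Big)^m\le2.
\]
So $Y'$ contains a set from $\supp\lambda'$ with probability at least $1/2$. We can couple $Y$ so that it contains $L$ independent copies of $Y'$. Hence $\pP[Y\cup\sigma\in\cY]\le2^{-L}<n^{-2W}$, a contradiction.
\end{proof}

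\subsection{From small flowers to rich flowers}
We use a weighted form of the density-restoring partition of \cite{GPW}.

\begin{lemma}[Partition lemma]\label{lem:part}
Let $P$ be a probability measure on objects, each carrying a vertex set $Z$. Let $0<\gamma<1$, and let $\omega(A)=\prod_{v\in A}\omega_v$ for weights $\omega_v\in(0,1)$. There are disjoint \emph{cells} which cover all but at most $\gamma$ of the mass, such that each cell $\mathcal C$ has a \emph{kernel} $\tau$ with the following properties:
\begin{enumerate}
\item $\tau\subseteq Z$ throughout $\mathcal C$, and $P(\mathcal C)\ge\gamma\,\omega(\tau)$.
\item $P(A\subseteq Z\mid\mathcal C)\le\omega(A)$ whenever $A\cap\tau=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
While the uncovered mass exceeds $\gamma$, let $P'$ be $P$ conditioned on the uncovered objects. Take an inclusion-maximal $\tau$ with $P'(\tau\subseteq Z)\ge\omega(\tau)$, which exists because $\emptyset$ qualifies. Make a cell from the uncovered objects with $\tau\subseteq Z$. The second property follows from maximality.
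\end{proof}

\begin{lemma}\label{lem:rich}
Suppose that $\cY$ is stable. If an admissible small flower violates $\ell$, then so does an admissible rich flower.
\end{lemma}
\begin{proof}
Let $\theta=p^tk^{-30}$, so that $\theta^q\ge n^{-\delta}$. We modify the flower in rounds $j=1,\dots,q$, and never enlarge its supports. Before round $j$, it will be admissible and satisfy the following:
\begin{enumerate}
\item $|\rho|\le qd+(j-1)t$.
\item For $i<j$, $\nu_i$ is $(n^{0.996}\theta^{j-1})$-spread over $\rho_i$.
\item For $i\ge j$, $\nu_i$ is $(Rn^{-\delta}\theta^{j-1})$-spread over $\rho_i$, and $\nu_i\le2^{j-1}n^dp^{-m_i|\rho_{-i}|}\mu_i$.
\end{enumerate}
In round $j$, apply Lemma~\ref{lem:part} to $\nu_j$, with the sets $x\setminus\rho_j$, weights $n^{-0.996}$, and $\gamma=1/2$. By \eqref{eq:mu}, each kernel $T$ satisfies
\[
\tfrac12n^{-0.996|T|}\le\nu_j[T]\le2^qn^{d-0.999|T|}.
\]
Hence $|T|\le(d+1)/0.003\le t$.

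Let $\lambda(T)$ be the total mass of the cells with kernel $T$. Then $|\lambda|\ge1/2$, and $\lambda$ is $Rn^{-2\delta}$-spread. Since $q\eps<1/2$, Lemmas~\ref{lem:ext} and~\ref{lem:stable} give a kernel $T$ such that $\rho\cup T\in\cY$ and $\nu_i^T$ exists for all $i\ne j$. Replace $\rho$ by $\rho\cup T$, condition $\nu_j$ on a cell with kernel $T$, and replace every other $\nu_i$ by $\nu_i^T$. This is a flower, because $\rho\cup T$ is a clique and $x\setminus\rho_i\sim T$ on the support of $\nu_i^T$. Since $\nu_i^T\le2p^{-m_i|T|}\nu_i$, the three properties hold for $j+1$.

After the last round, $|\rho|\le q(d+t)\le W-1$ and the flower is $n^{0.995}$-spread.
\end{proof}

\section{Passing from a line to its premises}\label{sec:rules}

In this section, we prove the following.

\begin{lemma}\label{lem:rules}
Suppose that $\cY$ is stable and that an admissible rich flower $F=(\rho,\nu_1,\dots,\nu_q)$ violates a line $\ell$ of a refutation. Then $\ell$ is not an axiom, and some admissible ordinary flower violates one of the premises used to derive $\ell$.
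\end{lemma}

\subsection{Warm-up: axioms and cuts}
No flower violates a line which holds on all transversals. If $F$ violates $1-z_u-z_v$, then all of its transversals contain $u$ and $v$. Spreadness forces $u,v\in\rho$, so $u\sim v$. Thus $\ell$ is not an axiom.

Suppose that $\ell$ is a cut with premises $\ell',\ell''$. Let $b_j$ be a median of $(\ell')^j$ under $\nu_j$. If $\sum_jb_j<0$, condition each $\nu_j$ on $(\ell')^j\le b_j$. The resulting flower violates $\ell'$. Otherwise, condition each $\nu_j$ on $(\ell')^j\ge b_j$. On the resulting flower we have $\ell'\ge0$ and $\ell<0$, so it violates $\ell''$. In either case the new flower is admissible and $(n^{0.995}/2)$-spread, as needed.

\subsection{A balancing lemma}
For the semidefinite step, we construct a pseudo-expectation. Since the coefficients of the lines are unbounded, its marginals must agree exactly. The following lemma provides this.

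For probability spaces $(\Omega_i,\nu_i)$ and $(\Omega_j,\nu_j)$, a function $K$ on $\Omega_i\times\Omega_j$ acts by $(Kg)(x)=\E_{x'\sim\nu_j}K(x,x')g(x')$. Inner products, means, and norms refer to the measures $\nu_i$ unless we indicate otherwise.

\begin{lemma}[Balancing lemma]\label{lem:bal}
For $i\ne j$, let $K_{ij}=K_{ji}^\top$ be a nonnegative function on $\Omega_i\times\Omega_j$. Suppose that
\[
|\inp{f}{(K_{ij}-1)g}|\le\eta\|f\|_\infty\|g\|_\infty\quad\text{for all }f,g,
\]
where $\eta\le(20q)^{-2}$. Then there are probability measures $\pi_i$ on $\Omega_i$ and $\pi_{ij}=\pi_{ji}^\top$ on $\Omega_i\times\Omega_j$ such that:
\begin{enumerate}
\item $\pi_{ij}$ has marginals $\pi_i$ and $\pi_j$, and is supported where $K_{ij}(x,x')\nu_i(x)\nu_j(x')>0$.
\item $|\Cov_{\pi_{ij}}(f,g)|\le q^{-1}(\Var_{\pi_i}f\cdot\Var_{\pi_j}g)^{1/2}$ for all $f,g$.
\end{enumerate}
\end{lemma}
\begin{proof}
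We use Grothendieck's factorization theorem (see \cite{Pis}). It states that if a real bilinear form on two finite sets satisfies $|B(f,g)|\le\eta\|f\|_\infty\|g\|_\infty$, then there are probability measures $\alpha,\alpha'$ with $|B(f,g)|\le2\eta\|f\|_{L^2(\alpha)}\|g\|_{L^2(\alpha')}$. Let $\alpha_{ij},\alpha_{ji}$ be these measures for $K_{ij}-1$, and let
\[
D_i=\Big\{x:\sum_{j\ne i}\alpha_{ij}(x)\le4q\,\nu_i(x)\Big\}.
\]
Then $\nu_i(D_i)\ge3/4$, and for $f,g$ supported on $D_i,D_j$,
\begin{equation}\label{eq:op}
|\inp{f}{(K_{ij}-1)g}|\le8q\eta\|f\|_2\|g\|_2 .
\end{equation}

Let $\mathcal A$ be the set of families $(a_{ij})_{i\ne j}$ in which $a_{ij}:\Omega_i\to[0,2]$ has mean $1$ and vanishes outside $D_i$. This set is nonempty, compact, and convex. Given $a\in\mathcal A$, define
\[
h_{ij}=K_{ij}a_{ji},\qquad\psi_i=\mathbf 1_{D_i}\prod_{l\ne i}\min(1,h_{il})^2,\qquad e_{ij}=\psi_i/h_{ij},
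\]
with $e_{ij}=0$ where $h_{ij}=0$. Then $e_{ij}$ depends continuously on $a$, and $0\le e_{ij}\le\sqrt{\psi_i}\le1$. We have $\|h_{il}-1\|_1\le2\eta$, and $e_{ij}\ge1-2\sum_{l\neq i}|h_{il}-1|$ on $D_i$. Therefore $\E e_{ij}\ge3/4-4q\eta\ge1/2$. It follows that $a\mapsto(e_{ij}/\E e_{ij})$ maps $\mathcal A$ continuously into itself. Let $a$ be a fixed point, which exists by Brouwer's theorem.

The measure $K_{ij}(x,x')a_{ij}(x)a_{ji}(x')\nu_i(x)\nu_j(x')$ has mass at least $1-4\eta\ge1/2$. Let $\pi_{ij}$ be its normalization. Its first marginal is proportional to $a_{ij}h_{ij}\nu_i$, and hence to $\psi_i\nu_i$, which does not depend on $j$. This defines $\pi_i$ and proves the first statement.

For the second statement, assume that $\E_{\pi_i}f=\E_{\pi_j}g=0$, and let $f'=fa_{ij}$ and $g'=ga_{ji}$. Since $a_{ij}^2\nu_i\le4\psi_i\nu_i\le4\pi_i$, we have $\|f'\|_2^2\le4\Var_{\pi_i}f$, and likewise for $g'$. Also $\inp{f'}{K_{ij}a_{ji}}=0$, so \eqref{eq:op} gives $|\E f'|\le16q\eta\|f'\|_2$. A second use of \eqref{eq:op} gives
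\[
|\Cov_{\pi_{ij}}(f,g)|\le2|\inp{f'}{K_{ij}g'}|\le48q\eta\|f'\|_2\|g'\|_2\le192q\eta\,(\Var_{\pi_i}f\cdot\Var_{\pi_j}g)^{1/2}.
\]
Finally, $192q\eta\le1/q$.
\end{proof}

\subsection{The semidefinite step}
Suppose that $\ell$ is derived by \eqref{eq:ls}, and that no admissible ordinary flower violates any $\ell_v$. We derive a contradiction in three steps.

\paragraph{Step 1: thresholds for the premises.}
Fix a block in group $j$. If it contains a core vertex $v$, call $v$ \emph{usable} and set $\nu_i^v=\nu_i$ for all $i$. If the block has no core vertex, call a vertex $v$ of the block usable when
\begin{enumerate}
\item $\nu_j[\{v\}]\ge n^{-1.001}$,
\item $\rho\cup\{v\}\in\cY$, and
\item the measure $\nu_i^v:=\nu_i^{\{v\}}$ of Lemma~\ref{lem:ext}, with $h=1$, exists for all $i\ne j$.
\end{enumerate}
In this case, let $\nu_j^v$ be $\nu_j$ conditioned on containing $v$. By Lemmas~\ref{lem:ext} and~\ref{lem:stable}, the vertex which $\nu_j$ picks in the block is usable with probability at least $1-q\eps-n^{-0.001}\ge1-2q\eps$.

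For usable $v$, the flower $(\rho\cup\{v\},\nu_1^v,\dots,\nu_q^v)$ is admissible and $n^{0.989}$-spread. For the conditioned measure, this holds because $\nu_j^v[A]\le n^{1.001-0.995(|A|+1)}$ when $A$ avoids $\rho\cup\{v\}$.

Let $b_{v,i}$ be the least number with $\nu_i^v\{\ell_v^i\le b_{v,i}\}\ge\eps$. Conditioning on these $q$ events gives an admissible ordinary flower, which does not violate $\ell_v$. Thus
\begin{equation}\label{eq:thr}
\sum_ib_{v,i}\ge0,\qquad\text{and}\qquad\nu_i^v\{\ell_v^i\ge b_{v,i}\}\ge1-\eps\quad\text{for all }i.
\end{equation}

\paragraph{Step 2: deleting pairs which miss a threshold.}
Let $i\ne j$, and consider a block of group $j$. We say that $(x,x')\in\Omega_j\times\Omega_i$ \emph{passes} this block if the vertex $v$ of $x$ in the block is usable, $\ell_v^j(x)\ge b_{v,j}$, and $\ell_v^i(x')\ge b_{v,i}$. Passing a block of group $i$ is defined symmetrically. Let $K_{ji}(x,x')=\phi(x\setminus\rho,x'\setminus\rho)$ if the pair passes all blocks of both groups, and let $K_{ji}(x,x')=0$ otherwise.

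Give each pair the weight $\phi(x\setminus\rho,x'\setminus\rho)\nu_j(x)\nu_i(x')$. By Lemma~\ref{lem:count}, the total weight is at most $1+\eps$. If $v\in x$ is usable, then the weight of $(x,x')$ is at least
\[
(1+\eps)^{-1}\,\nu_j[\{v\}]\;\phi\big(x\setminus(\rho\cup\{v\}),\,x'\setminus\rho\big)\,\nu_j^v(x)\,\nu_i^v(x').
\]
Apply Lemma~\ref{lem:count} to the restrictions of $\nu_j^v$ and $\nu_i^v$ to the events in \eqref{eq:thr}. We find that the pairs which contain $v$ and pass its block have weight at least $(1-4\eps)\nu_j[\{v\}]$. Summing over usable $v$, the pairs which fail any one block have weight at most $3q\eps$.

There are at most $k$ blocks. Using Lemma~\ref{lem:count} once more, we obtain $|\inp{\mathbf 1_A}{(K_{ji}-1)\mathbf 1_B}|\le4kq\eps$ for all $A\subseteq\Omega_j$ and $B\subseteq\Omega_i$. So Lemma~\ref{lem:bal} applies with $\eta=16kq\eps\le k^{-8}$.

\paragraph{Step 3: the pseudo-expectation.}
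Let $\pE$ denote integration against the signed measure
\[
\sum_{i<j}\Big(\pi_{ij}\otimes\bigotimes_{l\ne i,j}\pi_l\Big)-\Big(\binom q2-1\Big)\bigotimes_l\pi_l
\]
on transversals. Its marginal on any two groups $i,j$ is $\pi_{ij}$. We make three observations.
\begin{enumerate}
\item $\pE\ell=\sum_j\E_{\pi_j}\ell^j<0$, because $\supp\pi_j\subse\supp\nu_j$ and $F$ violates $\ell$.
\item For any affine $g$, the covariance bound gives
\[
\pE g^2=(\pE g)^2+\sum_j\Var_{\pi_j}g^j+\sum_{i\ne j}\Cov_{\pi_{ij}}(g^i,g^j)\ge0.
\]
\item Let $v$ lie in group $j$. Then
\[
\pE[z_v\ell_v]=\E_{\pi_j}[z_v\ell_v^j]+\sum_{i\ne j}\E_{\pi_{ji}}[z_v\ell_v^i].
\]
Every pair in $\supp\pi_{ji}$ passes the block of $v$. Hence this expression is zero if $v$ is not usable, and is at least $\pi_j[\{v\}]\sum_ib_{v,i}\ge0$ if $v$ is usable.
\end{enumerate}
These contradict \eqref{eq:ls}, which completes the proof of Lemma~\ref{lem:rules}.\qed

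\section{Shrinking the core}\label{sec:shrink}

Lemmas~\ref{lem:rich} and~\ref{lem:rules} enlarge the core, so they cannot be iterated through a deep proof on their own. We now show how to shrink it again. Given a sufficiently varied collection of flowers, each group keeps only those of its core vertices which are popular, and averages over the rest. Different groups average over different subcollections. The extension lemma lets us fit the results back together.

\begin{lemma}[Recoupling lemma]\label{lem:shrink}
Let $P$ be a probability distribution on admissible ordinary flowers which violate $\ell$. Suppose that
\begin{equation}\label{eq:pack}
\E_P\,\nu_j\le n^w\mu_j\quad\text{for all }j,\qquad P(\tau\subseteq\rho)\le n^wr^{-|\tau|}\quad\text{for all }\tau\subseteq[n].
\end{equation}
Then some admissible small flower violates $\ell$.
\end{lemma}
\begin{proof}
\emph{Step 1: one partition for each group.} For each $j$, apply Lemma~\ref{lem:part} to $P$, using the cores as the vertex sets and taking $\gamma=\eps$. Give weight $n^{-0.98}$ to the vertices in group $j$ and weight $n^{-0.97}$ to all other vertices. Call the resulting cells \emph{$j$-cells}.

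Let $\tau$ be the kernel of a $j$-cell, and let $a=|\tau_j|$ and $b=|\tau_{-j}|$. By \eqref{eq:pack} and \eqref{eq:mu},
\[
\eps\, n^{-0.98a-0.97b}\le P(\tau\subseteq\rho)\le n^w\min\{2n^{-0.999a},\,r^{-a-b}\}.
\]
Since $2/\eps\le n^w$, this gives
\[
0.019a\le2w+0.97b,\qquad(0.01-3\delta)b\le2w+3\delta a.
\]
The first inequality implies $a\le110w+55b$. Substituting into the second gives $b\le250w$. Hence
\begin{equation}\label{eq:kernel}
|\tau|\le15000w\le d/2.
\end{equation}
Note that this bound does not depend on the sizes of the original cores.

\emph{Step 2: averaging within a cell.} For a flower $F$, let $\beta_j(F)$ be the maximum of $\ell^j$ on $\supp\nu_j$. Then $\sum_j\beta_j(F)<0$ on the support of $P$. For a $j$-cell $\mathcal C$ with kernel $\tau$, let $\beta_{\mathcal C}$ be the least number with $P(\beta_j\le\beta_{\mathcal C}\mid\mathcal C)\ge\eps$, and define
\[
\nu_{\mathcal C}=\E_P[\nu_j\mid\mathcal C,\ \beta_j\le\beta_{\mathcal C}].
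\]
Every $x\in\supp\nu_{\mathcal C}$ lies in $\cU_j$ and satisfies $\tau_j\subseteq x$, $x\sim\tau_{-j}$, and $\ell^j(x)\le\beta_{\mathcal C}$. For a set $A$ in group $j$ which is disjoint from $\tau$,
\[
\nu_{\mathcal C}[A]\le\eps^{-1}\sum_{A'\subseteq A}P(A\cap\rho=A'\mid\mathcal C)\,R^{-|A\setminus A'|}\le\eps^{-1}(2/R)^{|A|}.
\]
So $\nu_{\mathcal C}$ is $(\eps R/2)$-spread over $\tau_j$. Moreover $P(\mathcal C)\ge\eps n^{-|\tau|}$, so \eqref{eq:pack} and \eqref{eq:kernel} give
\begin{equation}\label{eq:dense}
\nu_{\mathcal C}\le\eps^{-2}n^{|\tau|+w}\mu_j\le\tfrac12n^d\mu_j.
\end{equation}

\emph{Step 3: recoupling.} For a flower $F$ with core $\rho$, let $\tau^{(j)}$ be the kernel of its $j$-cell, or $\emptyset$ if it has no $j$-cell. Define
\[
\sigma(F)=\bigcup_j\big(\tau^{(j)}\big)_j\subseteq\rho,\qquad T^{(j)}(F)=\sigma(F)_{-j}\setminus\tau^{(j)}.
\]
Within a $j$-cell $\mathcal C$ with kernel $\tau$, the set $T^{(j)}(F)$ is contained in $\rho_{-j}\setminus\tau$. Its conditional distribution is therefore $n^{0.97}$-spread. Apply Lemma~\ref{lem:ext} to this distribution and $\nu_{\mathcal C}$, with $h=W$.

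For each $j$, each of the following events has $P$-probability at most $\eps$:
\begin{enumerate}
\item $F$ has no $j$-cell.
\item $F$ has a $j$-cell $\mathcal C$, and $\beta_j(F)<\beta_{\mathcal C}$.
\item $F$ has a $j$-cell $\mathcal C$, and $T^{(j)}(F)$ is exceptional for $\nu_{\mathcal C}$.
\end{enumerate}
Since $3q\eps<1$, some $F\in\supp P$ avoids all of these events. Let $\sigma=\sigma(F)$, let $\mathcal C_j$ be the $j$-cell of $F$, and let $\nu'_j=(\nu_{\mathcal C_j})^{T^{(j)}(F)}$.

We check that $(\sigma,\nu_1',\dots,\nu_q')$ has the required properties. The set $\sigma$ is a clique in $\cY$, since it is contained in the core of $F$. Every $x\in\supp\nu_j'$ lies in $\cU_j$, contains $\sigma_j$, and is adjacent to $(\tau^{(j)})_{-j}\cup T^{(j)}(F)\supseteq\sigma_{-j}$. So this is an admissible flower. It violates $\ell$ because $\sum_j\beta_{\mathcal C_j}\le\sum_j\beta_j(F)<0$.

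Finally, its spread parameter is at least $\frac12\eps Rp^Wk^{-30}\ge Rn^{-\delta}$. We have $|\sigma_j|\le d$ by \eqref{eq:kernel}, and $\nu_j'\le n^dp^{-m_j|\sigma_{-j}|}\mu_j$ by \eqref{eq:dense}. Thus the flower is small.
\end{proof}

\section{Proving the length bound (Theorem~\ref{thm:main})}\label{sec:proof}

We first restate the recoupling lemma in dual form. To \emph{forbid} a set $\tau$ means to delete all sets containing $\tau$ from $\cY$.

\begin{lemma}\label{lem:remove}
Suppose that no admissible small flower violates $\ell$. Then we can shrink the sets $\cU_j$ and $\cY$ so that no admissible ordinary flower violates $\ell$. In doing so, each $\mu_j(\cU_j)$ decreases by at most $n^{-w}$, and $\pP[Y\in\cY]$ decreases by at most $2^Wn^{-w}$.
\end{lemma}
\begin{proof}
Consider the admissible ordinary flowers which violate $\ell$. Admissibility depends only on the core and the supports, so we keep one flower for each of the finitely many such choices. Maximize $\sum_F\lambda_F$ over $\lambda\ge0$, subject to $\sum_F\lambda_F\le1$ and
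\[
\sum_F\lambda_F\,\nu_j^F(x)\le n^w\mu_j(x)\quad\text{for all }j,x,\qquad\sum_{F:\tau\subseteq\rho^F}\lambda_F\le n^wr^{-|\tau|}\quad\text{for all }\tau.
\]
By Lemma~\ref{lem:shrink}, the maximum is less than $1$. At an optimum, every $F$ therefore has a positive coefficient in a tight constraint for some $x$ or $\tau$.

Delete every such $x$ from its set $\cU_j$, and forbid every such $\tau$. None of the flowers remains admissible. Summing the tight constraints shows that the deleted cliques in group $j$ have $\mu_j$-measure at most $n^{-w}$. Since a core has at most $2^W$ subsets, it also shows that the forbidden sets satisfy $\sum_\tau r^{-|\tau|}\le2^Wn^{-w}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Section~\ref{sec:par}, we may assume that $w\ge20$. Suppose that there is a refutation of length $S\le n^{w/20}$. We can build each premise from a constant axiom by adding one multiple of an earlier line at a time, and each such addition is a cut. This gives a refutation of length at most $n^2S^2\le n^{w/4}$ in which every premise used is itself an earlier line.

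Start with $\cU_j=\Omega_j$ and $\cY=2^{[n]}$. We process the lines in order, maintaining that \emph{no admissible ordinary flower violates a processed line}. Further deletions cannot destroy this property. For each line $\ell$, we do the following.
\begin{enumerate}
\item While there is a $\sigma\in\cY$ with $|\sigma|\le W$ and $\pP[Y\cup\sigma\in\cY]<n^{-2W}$, forbid it. Afterwards, $\cY$ is stable.
\item By Lemmas~\ref{lem:rich} and~\ref{lem:rules} and our invariant, no admissible small flower violates $\ell$. Apply Lemma~\ref{lem:remove}, which extends the invariant to $\ell$.
\end{enumerate}
Forbidding a set in the first step lowers $\pP[Y\in\cY]$ by less than $n^{-2W}$, and no set is forbidden twice. Hence, after all lines have been processed,
\[
\mu_j(\cU_j)\ge1-n^{-3w/4}\ge\tfrac12,\qquad\pP[Y\in\cY]\ge1-(n+1)^Wn^{-2W}-2^Wn^{-3w/4}>0.
\]
In particular, $\emptyset\in\cY$. Consider the flower with empty core whose measures are the $\mu_j$ conditioned on $\cU_j$. It is admissible, and it is ordinary by \eqref{eq:mu}. It violates the last line $-1$, which contradicts the invariant.

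Thus every refutation has length greater than $n^{w/20}\ge n^{ck/\xi^2}$.
\end{proof}

\section{Conclusion and further studies}
We have shown that, near the clique threshold of a random graph, generating and reusing semidefinite and integral cuts saves at most a constant factor in the exponent of exhaustive search. The two main ingredients were a separator bound for graph matrices on spread vectors and the recoupling lemma.

Two natural questions are not settled by our argument. First, for $G(n,1/2)$ our bound is $n^{\Omega((\log^2n)/k)}$, so it says nothing when $k$ is a power of $n$, as it is in the planted clique problem. The obstacle is that the total core size grows with the number of groups. Second, our reusable lines are linear, and our squares have degree two. It would be interesting to handle reusable inequalities of higher degree, or to bound the number of monomials in Sum-of-Squares proofs with negated variables.

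\begin{thebibliography}{99}
\bibitem{AMP} K. Ahn, D. Medarametla, and A. Potechin. Graph matrices: norm bounds and applications. arXiv:1604.03423.
\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu, and J. Zhang. Improved bounds for the sunflower lemma. \emph{Ann. of Math.} 194, 2021.
\bibitem{Ats} A. Atserias. Hard clique formulas for resolution. arXiv:2601.12503, 2026.
\bibitem{ABR} A. Atserias, I. Bonacina, S. F. de Rezende, M. Lauria, J. Nordstr\"om, and A. Razborov. Clique is hard on average for regular resolution. \emph{J. ACM} 68, 2021.
\bibitem{BHK} B. Barak, S. Hopkins, J. Kelner, P. Kothari, A. Moitra, and A. Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.} 48, 2019.
\bibitem{BIS} P. Beame, R. Impagliazzo, and A. Sabharwal. The resolution complexity of independent sets and vertex covers in random graphs. \emph{Comput. Complexity} 16, 2007.
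\bibitem{BGL} O. Beyersdorff, N. Galesi, and M. Lauria. Parameterized complexity of DPLL search procedures. \emph{ACM Trans. Comput. Log.} 14, 2013.
\bibitem{Dash} S. Dash. Exponential lower bounds on the lengths of some classes of branch-and-cut proofs. \emph{Math. Oper. Res.} 30, 2005.
\bibitem{REGJR} S. F. de Rezende, D. Engstr\"om, Y. Ghannane, D. A. Janett, and A. Riazanov. Average-case hardness of binary-encoded clique in proof and communication complexity. ICALP 2026. arXiv:2605.10941.
\bibitem{REGR} S. F. de Rezende, D. Engstr\"om, Y. Ghannane, and K. Risse. Superpolynomial length lower bounds for tree-like semantic proof systems with bounded line size. arXiv:2604.28172, 2026.
\bibitem{RPR} S. F. de Rezende, A. Potechin, and K. Risse. Clique is hard on average for Sherali--Adams with bounded coefficients. arXiv:2404.16722, 2024.
\bibitem{FK} U. Feige and R. Krauthgamer. The probable value of the Lov\'asz--Schrijver relaxations for maximum independent set. \emph{SIAM J. Comput.} 32, 2003.
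\bibitem{GGKS} A. Garg, M. G\"o\"os, P. Kamath, and D. Sokolov. Monotone circuit lower bounds from resolution. \emph{Theory Comput.} 16, 2020.
\bibitem{GPW} M. G\"o\"os, T. Pitassi, and T. Watson. Query-to-communication lifting for BPP. \emph{SIAM J. Comput.} 49, 2020.
\bibitem{GHP} D. Grigoriev, E. Hirsch, and D. Pasechnik. Complexity of semialgebraic proofs. \emph{Mosc. Math. J.} 2, 2002.
\bibitem{LS} L. Lov\'asz and A. Schrijver. Cones of matrices and set-functions and 0--1 optimization. \emph{SIAM J. Optim.} 1, 1991.
\bibitem{LMMPZ} S. Lovett, R. Meka, I. Mertz, T. Pitassi, and J. Zhang. Lifting with sunflowers. ITCS 2022.
\bibitem{Pang} S. Pang. Large clique is hard on average for resolution. ECCC TR19-068, 2019.
\bibitem{Pis} G. Pisier. Grothendieck's theorem, past and present. \emph{Bull. Amer. Math. Soc.} 49, 2012.
\bibitem{PS} T. Pitassi and N. Segerlind. Exponential lower bounds and integrality gaps for tree-like Lov\'asz--Schrijver procedures. \emph{SIAM J. Comput.} 41, 2012.
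\bibitem{Raz} A. Razborov. Lower bounds on the monotone complexity of some Boolean functions. \emph{Dokl. Akad. Nauk SSSR} 281, 1985.
\bibitem{Ros} B. Rossman. The monotone complexity of $k$-clique on random graphs. \emph{SIAM J. Comput.} 43, 2014.
\bibitem{Sin} R. Sinkhorn. A relationship between arbitrary positive matrices and doubly stochastic matrices. \emph{Ann. Math. Statist.} 35, 1964.
\end{thebibliography}
\end{document}
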